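\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\length}{\mathrm{length}}
\newcommand{\wH}{\widetilde H}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{A periodic version of Klingenberg's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Morse theoretic proof that Anosov geodesic flows have no conjugate points gives information on the closed geodesics only, and reaches the other geodesics through the closing lemma. We show that in dimension three no closing lemma is needed: a closed Riemannian 3-manifold whose closed geodesics are hyperbolic and of even index has no conjugate points. On a closed hyperbolic 3-manifold, any metric with conjugate points and with one hyperbolic minimizing closed geodesic has infinitely many closed geodesics with conjugate points. In every dimension, when the fundamental group is Gromov hyperbolic, we characterize Anosov geodesic flows by their closed orbits. In particular, a negative upper bound for the curvature along the closed geodesics then holds everywhere.
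\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

A geodesic $\gamma:\R\to M$ in a closed connected Riemannian manifold $(M,g)$ has \emph{conjugate points} when some non-zero Jacobi field along $\gamma$ vanishes twice. The manifold is \emph{without conjugate points} when this happens for no geodesic. Equivalently, every geodesic of the universal cover is a \emph{line}, meaning that it realizes the distance between any two of its points. A closed geodesic has conjugate points if and only if one of its iterates has positive Morse index \cite{Bot56}. It is called \emph{hyperbolic} when its linearized Poincar\'e map has no eigenvalue on the unit circle, and \emph{minimizing} when it is non-contractible and has the least length in its free homotopy class.

A theorem of Klingenberg \cite{Kli74} states that $(M,g)$ has no conjugate points if its geodesic flow is Anosov. Complete proofs were given by Anosov \cite{Ano85} and Ma\~n\'e \cite{Man87}, and the original Morse theoretic argument was recently repaired by Assouline and Mazzucchelli \cite{AM26}. That argument has three steps. The Anosov splitting forces the closed geodesics to be hyperbolic and of even index. Morse theory then shows that all the indices vanish. Finally, the closing lemma makes the closed geodesics dense in the unit tangent bundle $SM$, and transfers the conclusion to all geodesics.

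The last step is the only one that reaches the non-closed geodesics, and it is unavailable for a general metric. One is led to ask whether the closed geodesics detect conjugate points by themselves, when nothing is assumed about their distribution or about the rest of the flow. Our first result says that, in dimension three, the outcome of the first step is already enough.

\begin{MainThm}\label{mt:A}
Let $(M,g)$ be a closed connected Riemannian $3$-manifold all of whose closed geodesics are hyperbolic and have even index. Then $(M,g)$ has no conjugate points.
\end{MainThm}

No uniformity is required of the hyperbolicity. We deduce Theorem~\ref{mt:A} from the following statement, which involves a single hyperbolic closed geodesic and allows all the others to be degenerate and non-isolated.

\begin{MainThm}\label{mt:B}
Let $M$ be a closed connected $3$-manifold that admits a metric of curvature $-1$, and let $g$ be any Riemannian metric on $M$ with at least one hyperbolic minimizing closed geodesic. If $(M,g)$ has conjugate points, then infinitely many geometrically distinct closed geodesics have conjugate points.
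\end{MainThm}

The assumption on $g$ excludes very little. The conclusion also holds if some minimizing closed geodesic has conjugate points (Remark~\ref{r:axes}). By Bott's iteration theory \cite{Bot56}, a non-hyperbolic closed geodesic without conjugate points has a multiple eigenvalue on the unit circle. Thus a metric is left out only if all its minimizing closed geodesics, in all homotopy classes, have such an eigenvalue.

When the hyperbolicity is uniform, we can treat all dimensions. We denote by $\Lambda_g\subset SM$ the closure of the union of the periodic orbits of the geodesic flow.

\begin{MainThm}\label{mt:C}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$, and assume that $n=3$ or that $\pi_1(M)$ is Gromov hyperbolic. The geodesic flow is Anosov if and only if $\Lambda_g$ is a hyperbolic set and all closed geodesics have even index.
\end{MainThm}

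\begin{MainCor}\label{mt:D}
Let $(M,g)$ be as in Theorem~\ref{mt:C}. If every plane containing the velocity of a closed geodesic has sectional curvature at most $-1$, then all sectional curvatures of $(M,g)$ are at most $-1$.
\end{MainCor}

The closest earlier results concern the structural stability conjecture. Contreras and Mazzucchelli \cite{CM24} proved that the geodesic flow of a closed surface is Anosov if $\Lambda_g$ is hyperbolic and the Kupka-Smale transversality condition holds. They need no parity assumption, but their tools are specific to three-dimensional flows. In higher dimension, Rifford and Ruggiero \cite{RR21} and Potrie and Ruggiero \cite{PR23} studied the same problem for manifolds that are assumed to have no conjugate points, under further conditions such as the quasi-convexity of the universal cover and the divergence of geodesic rays. In our results the absence of conjugate points is part of the conclusion.

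We do not know whether Theorems~\ref{mt:A} and~\ref{mt:B} extend to dimension $n\geq4$ for Gromov hyperbolic fundamental groups, nor whether the assumption on $g$ in Theorem~\ref{mt:B} can be dropped. Removing the assumption on $\pi_1(M)$ from Theorem~\ref{mt:C} would require ruling out aspherical manifolds with only finitely many closed geodesics, all hyperbolic and minimizing. The existence of infinitely many closed geodesics has now been established for finite fundamental groups \cite{CG26}, but it remains open for aspherical manifolds.

The proof of Theorem~\ref{mt:B} goes as follows. Assume that only finitely many closed geodesics have conjugate points. We first show that the low sublevel sets of the length, in each free homotopy class, become rationally acyclic when lifted to the universal cover. This is in the spirit of Bangert and Klingenberg \cite{BK83}, but our closed geodesics need not be isolated. We combine Smith theory with a uniform bound for the lifespan of homology classes, as Shelukhin \cite{She22} did in Hamiltonian dynamics. Next we study the lines of the universal cover, which go back to Morse \cite{Mor24}. The connectedness of the sublevel sets implies that each point at infinity is the center of a single horofunction. Here we rely on the Sard type argument that Mather \cite{Mat03} and Fathi, Figalli, and Rifford \cite{FFR09} applied to the quotient Aubry set; for the axes of a manifold without conjugate points, related arguments appear in \cite{CS86,IK14}. It follows that the union of the lines joining two points at infinity, which we call a strip, is connected. One hyperbolic closed geodesic makes the strip acyclic whenever its two endpoints are generic. On the other hand, if there are conjugate points, a cohomological argument gives an open set of points at infinity each of which is the end of a strip that encloses a tube. The other end of the tube turns out to depend injectively on the first one. By invariance of domain both ends can be taken generic, which is a contradiction.

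\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the background. In Section~\ref{s:index_zero} we prove the acyclicity of the sublevel sets, and in Section~\ref{s:strips} we draw its consequences for horofunctions and strips. The main results are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Closed geodesics of even index}
The Morse theoretic part of \cite{AM26}, from Corollary~4.3 there to the proof of Theorem~1(ii) on the uniqueness of closed geodesics, uses the Anosov assumption only through the hyperbolicity of the closed geodesics and the parity of their indices. It therefore proves the following.

\begin{theorem}[Klingenberg, Assouline-Mazzucchelli]\label{t:AM}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension at least two whose closed geodesics are hyperbolic and of even index. Then $M$ is aspherical, the centralizer of every non-trivial element of $\pi_1(M)$ is infinite cyclic, and every closed geodesic is minimizing, hence of index zero.
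\end{theorem}

The first two assertions are \cite[Cor.~4.6 and Lemma~4.8]{AM26}. Theorem~\ref{t:AM} is not used in the proof of Theorem~\ref{mt:B}.

\subsection{The universal cover}\label{ss:cover}
From now until the end of Section~\ref{s:strips}, $(M,g)$ is a closed aspherical Riemannian manifold of dimension $n\geq2$ whose fundamental group $\Gamma$ is Gromov hyperbolic. In particular $\Gamma$ is torsion-free and non-elementary. We denote by $(X,d)$ the universal cover, by $o\in X$ a basepoint, by $\partial X$ the Gromov boundary, and by $\partial^2X$ the space of pairs of distinct points of $\partial X$. For $\alpha\in\Gamma\setminus\{1\}$ we set
\[
d_\alpha(x):=d(x,\alpha x),\qquad \tau(\alpha):=\lim_{m\to\infty}\tfrac1m\,d(o,\alpha^mo),
\]
so that $d_\alpha\geq\tau(\alpha)$ and $\tau(\alpha^m)=m\tau(\alpha)$ for $m\geq1$. We write $\alpha_k\to(\eta,\xi)$ when $\alpha_k^{-1}o\to\eta\in\partial X$ and $\alpha_ko\to\xi\in\partial X$. The following facts are standard \cite{CDP90,BH99}.

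\begin{enumerate}[(G1)]
\setlength{\itemsep}{3pt}
\item Every pair in $\partial^2X$ is joined by a line, and the endpoints of a line or of a ray depend continuously on it. Two rays with the same endpoint stay at bounded distance. Quasi-geodesics with given constants are uniformly close to the minimal geodesics with the same endpoints. The lines meeting a given compact set have endpoints in a compact subset of $\partial^2X$, and conversely.

\item Every $\alpha\neq1$ has $\tau(\alpha)>0$, has a repelling and an attracting fixed point $\alpha^-,\alpha^+\in\partial X$, and generates a subgroup of finite index in its centralizer. There is a constant $C$, independent of $\alpha$, such that $\min d_\alpha\leq\tau(\alpha)+C$, and such that $d_\alpha(z)\leq\max\{d_\alpha(x),d_\alpha(y)\}+C$ whenever $z$ lies on a minimal geodesic from $x$ to $y$.

\item All $\Gamma$-orbits in $\partial X$ are dense. If $\alpha_k\to(\eta,\xi)$, then $\alpha_k\zeta\to\xi$ for every $\zeta\in\partial X\setminus\{\eta\}$. Every $(\eta,\xi)\in\partial^2X$ is the limit of some sequence $\alpha_k$, and any such sequence satisfies $(\alpha_k^-,\alpha_k^+)\to(\eta,\xi)$ and $\tau(\alpha_k)\to\infty$.
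\end{enumerate}

A \emph{horofunction centered at} $\xi\in\partial X$ is a locally uniform limit $b$ of functions $d(\cdot,y_k)-d(o,y_k)$ with $y_k\to\xi$. It is 1-Lipschitz. A unit speed curve is \emph{calibrated} by a 1-Lipschitz function when the function decreases along it at unit rate; such a curve is a minimal geodesic. From every point of $X$ there issues a ray calibrated by $b$, and all such rays converge to $\xi$.

\subsection{Invariant paths}\label{ss:paths}
For $\alpha\neq1$, we consider the Hilbert manifold
\[
P_\alpha:=\big\{c\in W^{1,2}_{\mathrm{loc}}(\R,X)\ \big|\ c(t+1)=\alpha\, c(t)\ \ \forall t\in\R\big\}.
\]
It covers the component of the free loop space of $M$ determined by $\alpha$, and the deck group is the centralizer of $\alpha$. Let $L(c)$ and $E(c)=\int_0^1\|\dot c\|_g^2\,dt$ be the length and the energy of $c|_{[0,1]}$. We set
\[
P_\alpha^{<\ell}:=\{L<\ell\},\qquad P_\alpha(\lambda):=P_\alpha^{<\tau(\alpha)+\lambda}.
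\]
We shall use three other models for $P_\alpha^{<\ell}$: the same set with the $C^0$ topology, its subset $\{E<\ell^2\}$, and the finite dimensional manifold of geodesic polygons in $\{E<\ell^2\}$ with vertices at the times $j/N$, where $N>\ell^2/\inj(M,g)^2$. The natural maps between these spaces are weak homotopy equivalences, as one sees by reparametrizing paths and inscribing polygons; see \cite[Sec.~16]{Mil63} and \cite{Ano80}.

A point $x$ lies on some $c\in P_\alpha(\lambda)$ if and only if $d_\alpha(x)<\tau(\alpha)+\lambda$. Consider an arc of such a $c$, of length $s$, going from $x$ to $x'$. It is an initial piece of an arc made of $m\leq1+s/\tau(\alpha)$ full periods, and $m\tau(\alpha)\leq d(x,x')+mL(c)-s$. Hence
\begin{equation}\label{e:quasi}
d(x,x')\geq s-\lambda\big(1+s/\tau(\alpha)\big).
\end{equation}
For $\lambda\leq1$ and $\tau(\alpha)\geq2$, the path $c$ is thus a uniform quasi-geodesic from $\alpha^-$ to $\alpha^+$. Together with (G1) and (G3), this gives the following.

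\begin{lemma}\label{l:ball}
If $\alpha_k\to(\eta,\xi)\in\partial^2X$, some ball of $X$ meets every $c\in P_{\alpha_k}(1)$ for all large $k$. The arcs of these paths with endpoints in a given compact set have uniformly bounded length.\qed
\end{lemma}

An \emph{axis} of $\alpha$ is an $\alpha$-invariant line. If $\min d_\alpha=\tau(\alpha)$, the minimizers of $L$ on $P_\alpha$ are parametrizations of axes.

\subsection{Cohomology}
We denote by $H^*$ and $H_c^*$ the \v Cech cohomology and its compactly supported version, with rational coefficients. A compact space is \emph{acyclic} when it has the cohomology of a point. We recall three facts; see \cite{Spa66} for the first two. A closed subset $Y$ of a connected $m$-manifold with $H^m_c(Y)\neq0$ is the whole manifold. A proper surjection of locally compact metric spaces with acyclic fibers induces an isomorphism in $H^*_c$ (Vietoris-Begle theorem). Finally, by Bestvina and Mess \cite[Cor.~1.3]{BM91}, $\partial X$ has the cohomology of $S^{n-1}$. The exact sequence of the diagonal in $\partial X\times\partial X$ then gives
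\begin{equation}\label{e:BM}
H_c^{2n-2}(\partial^2X)\neq0.
\end{equation}

\section{Closed geodesics of index zero}\label{s:index_zero}

For $\epsilon>0$, we consider the following condition on $(M,g)$.
\begin{enumerate}
\item[$(\mathrm I_\epsilon)$] For every $\alpha\neq1$, every closed geodesic in the free homotopy class of $\alpha$ with length at most $(1+\epsilon)\tau(\alpha)$ has index zero.
\end{enumerate}

\begin{lemma}\label{l:finite}
If only finitely many geometrically distinct closed geodesics have conjugate points, then $(\mathrm I_\epsilon)$ holds for some $\epsilon>0$.
\end{lemma}

\begin{proof}
The ratio between the length of a non-contractible closed geodesic and the stable length $\tau$ of its class is unchanged by iteration and by reversal. If the ratio is 1, the geodesic lifts to a line and has no conjugate points. So the closed geodesics of positive index realize only finitely many ratios, all larger than~1.
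\end{proof}

The goal of this section is the following statement.

\begin{proposition}\label{p:acyclic}
Assume $(\mathrm I_\epsilon)$. For all $\alpha\neq1$ and $0<\lambda\leq\epsilon\tau(\alpha)$, the space $P_\alpha(\lambda)$ is non-empty and has the rational homology of a point.
\end{proposition}

\subsection{Contracting the sublevel sets}
The next two lemmas do not require $(\mathrm I_\epsilon)$. For $C\geq1$, let $\mathcal S_C(x,y)$ be the set of $C$-Lipschitz paths $c:[0,d(x,y)]\to X$ from $x$ to $y$ such that $\length(c|_{[s,t]})\leq t-s+C$ for all $s\leq t$. Since triangles are thin, any such $c$ satisfies $d(c(t),\gamma(t))\leq D$, where $\gamma$ is a minimal geodesic from $x$ to $y$ and $D$ depends only on $C$.

\begin{lemma}\label{l:combing}
For some $C$, there are paths $\sigma_{x,y}\in\mathcal S_C(x,y)$ that, once reparametrized linearly on $[0,1]$, depend continuously on $(x,y)\in X\times X$ in the $C^0$ topology.
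\end{lemma}

\begin{proof}
Since $X$ is contractible and $\Gamma$ acts freely, there is a smooth equivariant map $r:X\times X\times[0,1]\to X$ with $r(x,y,0)=x$, $r(x,y,1)=y$, and $r(x,x,\cdot)\equiv x$. By cocompactness, $r$ has bounded differential wherever $d(x,y)$ is bounded. Let $\chi(u):=\min\{1,\max\{0,u\}\}$. For $c_0,c_1\in\mathcal S_C(x,y)$ and $\theta\in[0,1]$, we define the \emph{switch}
\[
c_\theta(t):=r\Big(c_0(t),c_1(t),\chi\big(\theta(d(x,y)+1)-t\big)\Big).
\]
The notation is consistent for $\theta=0$ and $\theta=1$. The path $c_\theta$ follows $c_1$, crosses over during a time interval of length at most 1, and then follows $c_0$. Therefore $c_\theta\in\mathcal S_{C'}(x,y)$, where $C'$ depends only on $C$.

Each $(x_0,y_0)$ has a neighborhood on which there is a continuous choice of paths in $\mathcal S_2(x,y)$. If $x_0=y_0$, we take the minimal geodesics. Otherwise, we add two short geodesics at the ends of a fixed minimal geodesic from $x_0$ to $y_0$, and parametrize with constant speed. We choose a locally finite cover $W_1,W_2,\dots$ of $X\times X$, of order at most $2n+1$, by open sets carrying such choices $\sigma^i$. We also choose continuous functions $\theta_i:X\times X\to[0,1]$ supported in $W_i$ such that the interiors of the sets $\theta_i^{-1}(1)$ cover. Given $(x,y)$, we start from any $\sigma^i_{x,y}$ with $\theta_i(x,y)=1$. For each $j>i$ with $\theta_j(x,y)>0$, in increasing order, we switch from the current path to $\sigma^j_{x,y}$ with parameter $\theta_j(x,y)$. The result does not depend on the choice of $i$, is continuous in $(x,y)$, and involves at most $2n$ switches.
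\end{proof}

\begin{lemma}\label{l:depth}
There is $B>0$ such that, for all $\alpha\neq1$ and $\ell>\tau(\alpha)$, the space $P_\alpha^{<\ell+B}$ is non-empty and the inclusion $P_\alpha^{<\ell}\hookrightarrow P_\alpha^{<\ell+B}$ is null-homotopic in the $C^0$ topology.
\end{lemma}

\begin{proof}
The first assertion follows from (G2). We deform $c\in P_\alpha^{<\ell}$ by replacing $c|_{[0,s]}$ with $\sigma_{c(0),c(s)}$, for $s\in[0,1]$. Lengths stay below $\ell+C$, and we end at $\sigma_{x,\alpha x}$, where $x=c(0)$ satisfies $d_\alpha(x)<\ell$. Now fix $x_0$ with $d_\alpha(x_0)<\ell$, and move $x$ to $x_0$ along $\sigma_{x,x_0}$. This path is uniformly close to a minimal geodesic, so by (G2) the function $d_\alpha$ exceeds $\ell$ along it by at most a uniform constant. The same is then true of the lengths of the paths $\sigma_{z,\alpha z}$ with $z$ on $\sigma_{x,x_0}$.
\end{proof}

\subsection{Smith theory}
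We denote by $\wH_*$ the reduced singular homology, with the convention that $\wH_{-1}$ of the empty set is the coefficient ring.

\begin{lemma}\label{l:Smith}
Let $p$ be a prime, and let $Y_0\subset Y_1\subset\dots\subset Y_{m+2}$ be invariant open subsets of a finite dimensional manifold with a smooth $\Z_p$ action. Assume that $\wH_j(Y_i;\F_p)=0$ for all $j>m$ and all $i$, and that each inclusion $Y_i\hookrightarrow Y_{i+1}$ induces zero in $\wH_*(\,\cdot\,;\F_p)$. Then the inclusion of fixed point sets $Y_0^{\Z_p}\hookrightarrow Y_{m+2}^{\Z_p}$ induces zero in $\wH_*(\,\cdot\,;\F_p)$.
\end{lemma}

\begin{proof}
All coefficients are in $\F_p$. The reduced equivariant homology $\wH_*^{\Z_p}(Y_i)$ is the limit of a natural spectral sequence with $E^2_{s,j}=H_s(\Z_p;\wH_j(Y_i))$; see \cite[Sec.~VII.7]{Bro82}. Only the $m+2$ rows $j=-1,\dots,m$ can be non-zero. Each inclusion induces zero on $E^2$, hence on $E^\infty$, and so shifts the associated filtration by one step. Thus $\wH_*^{\Z_p}(Y_0)\to\wH_*^{\Z_p}(Y_{m+2})$ vanishes. The action is free off the fixed point set. Therefore, in large degrees $q$, we have natural isomorphisms
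\[
\wH_q^{\Z_p}(Y_i)\cong\wH_q^{\Z_p}(Y_i^{\Z_p})\cong\bigoplus_j\wH_j(Y_i^{\Z_p}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:acyclic}]
We begin with two observations. Let $\ell\leq(1+\epsilon)\tau(\alpha)$ be such that $\ell^2$ is a regular value of $E$; such values are dense, by Sard's theorem in the space of polygons. The corresponding sublevel set of closed polygons in $M$, in the class of $\alpha$, is the interior of a compact manifold with boundary. At each of its critical points the Hessian of $E$ has index zero and nullity less than $2n$. After a $C^2$-small perturbation, $E$ becomes a Morse function with all indices at most $2n$. So this sublevel set has the homotopy type of a finite complex of dimension at most $2n$. Passing to the cover and to increasing unions, we obtain, with any coefficients,
\begin{equation}\label{e:dim}
H_j(P_\alpha^{<\ell})=0,\qquad\forall j>2n,\ \ell\leq(1+\epsilon)\tau(\alpha).
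\end{equation}
Moreover, for regular $\ell^2$, the space $P_\alpha^{<\ell}$ is an infinite cyclic cover of a finite complex, with deck group $\langle\alpha\rangle$, by (G2). The element $\alpha$ acts as the time shift by 1, which is homotopic to the identity. Hence $H_*(P_\alpha^{<\ell};\Z)$ is a finitely generated $\Z[t^{\pm1}]$-module on which $t$ acts trivially, that is, a finitely generated abelian group.

Now let $\tau(\alpha)<\ell<\ell'\leq(1+\epsilon)\tau(\alpha)$, with $\ell'^2$ regular. Let $p$ be a prime such that $p(\ell'-\ell)\geq(2n+2)B$, where $B$ is given by Lemma~\ref{l:depth}. The group $\Z_p$ acts on $P_{\alpha^p}$ by $c\mapsto\alpha^{-1}c(\cdot+1/p)$. The fixed points are the paths $c(p\,\cdot)$ with $c\in P_\alpha$, and $E(c(p\,\cdot))=p^2E(c)$. We fix a large multiple $N$ of $p$. For $i=0,\dots,2n+2$, let $Y_i\subset P_{\alpha^p}$ be the space of polygons with vertices at the times $j/N$ and with $E<(p\ell+iB)^2$. It is an invariant open subset of $X^N$. Since $p\ell'\leq(1+\epsilon)\tau(\alpha^p)$, the assumptions of Lemma~\ref{l:Smith} hold with $m=2n$, by \eqref{e:dim} and Lemma~\ref{l:depth}. We infer that the inclusion $P_\alpha^{<\ell}\hookrightarrow P_\alpha^{<\ell'}$ induces zero in $\wH_*(\,\cdot\,;\F_p)$.

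Hence the image in $\wH_*(P_\alpha^{<\ell'};\Z)$ of any integral class of $P_\alpha^{<\ell}$ is divisible by all large primes. As this group is finitely generated, the image is a torsion element. So the inclusion induces zero in $\wH_*(\,\cdot\,;\Q)$. Every cycle of $P_\alpha(\lambda)$ lies in some $P_\alpha^{<\ell}$ with $\tau(\alpha)<\ell<\tau(\alpha)+\lambda$, and we can choose $\ell'$ below $\tau(\alpha)+\lambda$. Therefore $\wH_*(P_\alpha(\lambda);\Q)=0$ in all degrees, including $-1$.
\end{proof}

\begin{remark}\label{r:axes}
Under $(\mathrm I_\epsilon)$, Proposition~\ref{p:acyclic} gives $\min d_\alpha=\tau(\alpha)$ for all $\alpha\neq1$. So the lifts of all minimizing closed geodesics are axes. By Lemma~\ref{l:finite}, if one minimizing closed geodesic has conjugate points, then infinitely many closed geodesics do.
\end{remark}

\section{Horofunctions and strips}\label{s:strips}

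Throughout this section we assume $(\mathrm I_\epsilon)$. We say that a line is \emph{tangent} to an invariant set $\Lambda\subset SM$ when it is the lift of a geodesic whose orbit lies in $\Lambda$. We shall treat simultaneously the case $n=3$ and the case where the following condition holds.
\begin{enumerate}
\item[(U)] There is a compact hyperbolic set $\Lambda\subset SM$ such that every $\alpha\neq1$ has an axis tangent to $\Lambda$.
\end{enumerate}

\subsection{Hyperbolic axes}

\begin{lemma}\label{l:isolation}
Let $\Lambda\subset SM$ be a compact hyperbolic set. For each $\rho>0$ there is $\lambda>0$ with the following property. If $\alpha\neq1$ has an axis $\gamma$ tangent to $\Lambda$, then every $c\in P_\alpha(\lambda)$ lies in the $\rho$-neighborhood of $\gamma$.
\end{lemma}

\begin{proof}
It suffices to consider small values of $\rho$. Assume that the statement fails for sequences $\alpha_k$, $\gamma_k$, and $\lambda_k\to0$. The stable lengths $\tau(\alpha_k)$ are bounded from below by the systole. So, for large $k$, the space $P_{\alpha_k}(\lambda_k)$ is connected by Proposition~\ref{p:acyclic}, and it contains $\gamma_k$. Hence it contains a path $c_k$ whose maximal distance from $\gamma_k$ is exactly $\rho$. We use $\Gamma$ to move a point where the maximum is attained into a fixed compact set, parametrize $c_k$ by arclength from this point, and extract limits. The axes converge to a line $\gamma$ tangent to $\Lambda$. By \eqref{e:quasi}, the paths $c_k$ converge to a line $\gamma'$, whose maximal distance from $\gamma$ is $\rho$.

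With suitable unit speed parametrizations, $d(\gamma(t),\gamma'(t))=O(\rho)$ for all $t\in\R$. As $\gamma$ and $\gamma'$ are geodesics, their velocities are also $O(\rho)$-close at all times. But an orbit that stays close enough to an orbit of a hyperbolic set is a small time shift of it \cite{KH95}. So $\gamma$ and $\gamma'$ have the same image, which is a contradiction.
\end{proof}

\subsection{Uniqueness of horofunctions}
In dimension three we need the following lemma of Ferry \cite{Fer76}; see also \cite[App.~A]{FFR09}. If a real function $u$ on a subset of $\R^2$ satisfies $|u(x)-u(y)|\leq C|x-y|^2$, then its image has measure zero.

\begin{proposition}\label{p:unique}
Assume that $n=3$ or that \emph{(U)} holds. Then each $\xi\in\partial X$ is the center of a unique horofunction.
\end{proposition}

\begin{proof}
Let $b_1\neq b_2$ be horofunctions centered at $\xi$. Since both vanish at $o$, the difference $u:=b_1-b_2$ is not constant, say $u(x_1)>u(x_2)$. Let $\gamma_1$ be a ray from $x_1$ calibrated by $b_2$, and $\gamma_2$ a ray from $x_2$ calibrated by $b_1$. The function $u$ is non-decreasing along $\gamma_1$ and non-increasing along $\gamma_2$, and the two rays stay at bounded distance. Therefore $u(\gamma_i(t))$ has a finite limit $u_i$ as $t\to\infty$, and $u_1>u_2$.

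We choose times $t_k$ with $T_k:=t_{k+1}-t_k\to\infty$, and $h_k\in\Gamma$ such that $h_k\gamma_1(t_k)$ is bounded. After passing to a subsequence, we can assume that
\[
h_k\gamma_i(t_k)\to y_i,\qquad b_{j,k}:=b_j\circ h_k^{-1}+t_k\to\bar b_j,\qquad i,j\in\{1,2\},
\]
locally uniformly, and that the rays $h_k\gamma_1(t_k+\cdot)$ converge to a line with endpoints $(\bar\eta,\bar\xi)$. The function $\bar u:=\bar b_1-\bar b_2$ satisfies $\bar u(y_i)=u_i$. We set $\alpha_k:=h_kh_{k+1}^{-1}$. The points $\alpha_ky_i$ and $\alpha_k^{-1}y_i$ are $o(1)$-close to $h_k\gamma_i(t_{k+1})$ and $h_{k+1}\gamma_i(t_k)$ respectively. Hence $\alpha_k\to(\bar\eta,\bar\xi)$ and $d_{\alpha_k}(y_i)=T_k+o(1)$. Moreover $b_{j,k}\circ\alpha_k=b_{j,k+1}-T_k$, so that
\begin{equation}\label{e:drop}
b_{j,k}(x)-b_{j,k}(\alpha_kx)=T_k+o(1)
\end{equation}
uniformly for $x$ in compact sets. By Lemma~\ref{l:ball}, there is an open ball $W$ that contains $y_1,y_2$ and meets all the paths in $P_{\alpha_k}(1)$ for large $k$. In particular $d_{\alpha_k}$ attains its minimum $\tau(\alpha_k)$ in $W$, and \eqref{e:drop} gives $\tau(\alpha_k)=T_k+o(1)$. So there are $\lambda_k\to0$ such that each $y_i$ lies on a path in $P_{\alpha_k}(\lambda_k)$.

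Let $c\in P_{\alpha_k}(\lambda_k)$, and let $x$ be a point of $c$ in $W$. The arc of $c$ from $x$ to $\alpha_kx$ has length $T_k+o(1)$. By \eqref{e:drop}, along any of its subarcs, each $b_{j,k}$ decreases by the length of the subarc up to an error $o(1)$. Together with Lemma~\ref{l:ball}, this shows that
\begin{equation}\label{e:osc}
\bar u\text{ has oscillation $o(1)$ on }c(\R)\cap W,\ \text{ uniformly in }c\in P_{\alpha_k}(\lambda_k).
\end{equation}

If (U) holds, Lemma~\ref{l:isolation} implies that $y_1$ and $y_2$ are $o(1)$-close to one and the same axis of $\alpha_k$. By \eqref{e:osc} we get $u_1=u_2$, a contradiction.

Assume now that $n=3$. For $r>0$, let $Z_r$ be the set of midpoints of the geodesic segments of length $2r$ that are calibrated by both $\bar b_1$ and $\bar b_2$. We claim that
\begin{equation}\label{e:interval}
(u_2,u_1)\subset\bar u(Z_1).
\end{equation}
Let $a\in(u_2,u_1)$. The paths of $P_{\alpha_k}(\lambda_k)$ that meet $W\cap\{\bar u>a\}$ form a non-empty open set, and so do those that meet $W\cap\{\bar u<a\}$. Since $P_{\alpha_k}(\lambda_k)$ is connected, either some path belongs to both sets, or some path belongs to neither. In both cases, by \eqref{e:osc}, we find $z_k\in W$ with $\bar u(z_k)\to a$ and $d_{\alpha_k}(z_k)=T_k+o(1)$. We can assume that $z_k\to z$. By \eqref{e:drop}, a minimal geodesic from $z_k$ to $\alpha_kz_k$ is calibrated by both functions $b_{j,k}$ up to an error $o(1)$. Its initial unit piece converges, along a subsequence, to a segment calibrated by $\bar b_1$ and $\bar b_2$ that starts at $z$. The image under $\alpha_k^{-1}$ of its final unit piece is almost calibrated by both $b_{j,k+1}$, and converges to such a segment that ends at $z$. Thus $z\in Z_1$, which proves \eqref{e:interval}.

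Fix $r<\min\{1,\inj(M,g)\}/2$. Let $x\in Z_r$ be the midpoint of a calibrated segment from $x^-$ to $x^+$. For all $y\in X$ and $j\in\{1,2\}$, we have
\[
r-d(y,x^-)\leq\bar b_j(y)-\bar b_j(x)\leq d(y,x^+)-r,
\]
and therefore
\[
|\bar u(y)-\bar u(x)|\leq d(y,x^-)+d(y,x^+)-2r\leq C\,d(x,y)^2.
\]
The last inequality holds because the middle term is Lipschitz, is smooth near $x$, and attains its minimum 0 at $x$. By Ferry's lemma, $\bar u(Z_r\cap\Sigma)$ has measure zero for every smooth closed surface $\Sigma\subset X$. Each value in $\bar u(Z_1)$ is taken on a whole geodesic segment of length 1 contained in $Z_r$. Every such segment meets one of the spheres of radius $r$ centered at the points of a countable dense set. So $\bar u(Z_1)$ has measure zero, which contradicts \eqref{e:interval}.
\end{proof}

\subsection{Strips}\label{ss:strips}
For the rest of the section we assume that $n=3$ or that (U) holds, and we denote by $b_\xi$ the horofunction centered at $\xi$. By uniqueness, $d(\cdot,y)-d(o,y)\to b_\xi$ as $y\to\xi$, the map $\xi\mapsto b_\xi$ is continuous, and every ray converging to $\xi$ is calibrated by $b_\xi$. A calibrated curve has no corners, so \emph{two distinct lines with a common endpoint are disjoint}.

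For $(\eta,\xi)\in\partial^2X$, the \emph{strip} $A(\eta,\xi)\subset X$ is the union of the lines from $\eta$ to $\xi$. Its cross-section
\[
K(\eta,\xi):=A(\eta,\xi)\cap b_\xi^{-1}(0)
\]
is compact and non-empty, and depends upper semicontinuously on $(\eta,\xi)$. For $x\in K(\eta,\xi)$, let $\gamma_x$ be the line from $\eta$ to $\xi$ with $\gamma_x(0)=x$. The map $(x,t)\mapsto\gamma_x(t)$ is a homeomorphism $K(\eta,\xi)\times\R\to A(\eta,\xi)$.

For any line $\gamma$ from $\eta$ to $\xi$, the function
\[
\psi(x):=\lim_{T\to\infty}\big(d(x,\gamma(-T))+d(x,\gamma(T))-2T\big)
\]
is non-negative, vanishes on $\gamma$, and equals $b_\eta+b_\xi$ up to a constant. So it does not depend on $\gamma$, and it vanishes on $A(\eta,\xi)$. Conversely, if $\psi(x)=0$, then $\psi$ vanishes on the rays from $x$ calibrated by $b_\eta$ and by $b_\xi$, and these two rays form a line. Hence $A(\eta,\xi)=\psi^{-1}(0)$.

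Let $\alpha_k\to(\eta,\xi)$. Then
\[
d_{\alpha_k}(x)-d_{\alpha_k}(o)=\big(d(x,\alpha_kx)-d(o,\alpha_kx)\big)+\big(d(x,\alpha_k^{-1}o)-d(o,\alpha_k^{-1}o)\big)
\]
converges to $b_\xi(x)+b_\eta(x)$. Since the functions $d_{\alpha_k}$ and $\psi$ attain their minima in a common ball, we obtain the locally uniform convergence
\begin{equation}\label{e:limit}
d_{\alpha_k}-\tau(\alpha_k)\longrightarrow\psi.
\end{equation}

\begin{lemma}\label{l:single}
The set $K(\eta,\xi)$ is a single point in each of the following cases.
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item Condition \emph{(U)} holds. In this case the line from $\eta$ to $\xi$ is tangent to $\Lambda$.
\item $(\eta,\xi)=(\beta^-,\beta^+)$, where the class of $\beta$ contains a hyperbolic minimizing closed geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i) we take any $\alpha_k\to(\eta,\xi)$. In case (ii) we take $\alpha_k=\beta^k$, and let $\Lambda$ be the hyperbolic periodic orbit, suitably oriented. In both cases $\alpha_k$ has an axis $\gamma_k$ tangent to $\Lambda$, by Remark~\ref{r:axes} in the second one. A subsequence of the $\gamma_k$ converges to a line from $\eta$ to $\xi$ tangent to $\Lambda$. By \eqref{e:limit} and Lemma~\ref{l:isolation}, this line contains every zero of $\psi$.
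\end{proof}

The next lemma transfers topological information from the spaces of invariant paths to the strips.

\begin{lemma}\label{l:window}
Let $\alpha_k\to(\eta,\xi)\in\partial^2X$, and let $U$ be a neighborhood of $K:=K(\eta,\xi)$. For every small enough $\lambda>0$ and every $k$ large enough depending on $\lambda$, there is a continuous map $w:P_{\alpha_k}(\lambda)\to U$ such that $d(w(c),x)\leq4\lambda$ whenever $c$ passes through a point $x\in K$.
\end{lemma}

\begin{proof}
Let $W(R)$ be the open ball of center $o$ and radius $R$. We fix $R$ such that $W(R)$ contains $K$ and meets all the paths in $P_{\alpha_k}(1)$ for large $k$. Let $\lambda\in(0,1)$, let $k$ be large, and let $c\in P_{\alpha_k}(\lambda)$. By \eqref{e:limit}, we have $\psi<2\lambda$ on $c(\R)\cap W(2R+8)$. Consider an arc of $c$, of length $s$, going from $x$ to $x'$, with both endpoints in $W(2R+8)$. By Lemma~\ref{l:ball} it is shorter than a period, and so $s+d(x',\alpha_kx)\leq L(c)<d(x,\alpha_kx)+\lambda$. Since $\alpha_kx\to\xi$, for large $k$ we obtain
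\begin{equation}\label{e:almost}
s\leq b_\xi(x)-b_\xi(x')+2\lambda.
\end{equation}
We have $|b_\xi|<R$ on $W(R)$. Moving along $c$ from a point of $W(R)$ by a length $R+3$ in both directions, we see from \eqref{e:almost} that $c$ crosses $b_\xi^{-1}(0)$ within $W(2R+4)$. So the set
\[
I(c):=\big\{t\in\R\ \big|\ c(t)\in W(2R+4),\ |b_\xi(c(t))|<\lambda\big\}
\]
is non-empty. By \eqref{e:almost}, the restriction of $c$ to the convex hull of $I(c)$ has length at most $4\lambda$. The condition $t\in I(c)$ is open in $c$, so a partition of unity provides a continuous function $t(c)$ with values in this convex hull. We set $w(c):=c(t(c))$. This point lies in the compact set
\[
\overline{W(2R+8)}\cap\{\psi\leq2\lambda\}\cap\{|b_\xi|\leq5\lambda\},
\]
which is contained in $U$ if $\lambda$ is small. If $c(t)\in K$, then $t\in I(c)$, and so $d(w(c),c(t))\leq4\lambda$.
\end{proof}

\begin{lemma}\label{l:connected}
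Every strip is connected.
\end{lemma}

\begin{proof}
Let $x,x'\in K(\eta,\xi)$, and let $U$ be a neighborhood of $K(\eta,\xi)$. We take $\lambda$ small and $k$ large. By \eqref{e:limit}, there are paths $c,c'\in P_{\alpha_k}(\lambda)$ through $x$ and $x'$. They can be joined within $P_{\alpha_k}(\lambda)$ by Proposition~\ref{p:acyclic}. Applying the map $w$ of Lemma~\ref{l:window}, we see that $x$ and $x'$ are joined by a path in $U$. Since $U$ is arbitrary, the compact set $K(\eta,\xi)$ is connected.
\end{proof}

To treat the higher cohomology in the same way, we must close up the lines of a strip continuously. This is possible when they come together near both ends.

\begin{proposition}\label{p:generic}
Assume that $(M,g)$ has a hyperbolic minimizing closed geodesic. There is a dense $G_\delta$ set $G\subset\partial X$ such that $K(\eta,\xi)$ is acyclic for all distinct $\eta,\xi\in G$.
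\end{proposition}

\begin{proof}
Let $\beta\in\Gamma$ represent the class of that closed geodesic, and let $U_k^\pm$ be decreasing bases of open neighborhoods of $\beta^\pm$ in $X\cup\partial X$. We define
\[
G:=\bigcap_k G_k,\qquad G_k:=\big\{\xi\in\partial X\ \big|\ ho\in U_k^-\text{ and }h\xi\in U_k^+\text{ for some }h\in\Gamma\big\}.
\]
Each $G_k$ is open. It contains every point $f\beta^+$ with $f\in\Gamma$, as one sees by taking $h=\beta^{-m}f^{-1}$ with $m$ large. So $G$ is a dense $G_\delta$, by (G3) and Baire's theorem.

Let $\eta\neq\xi$ be in $G$, and set $K:=K(\eta,\xi)$ and $K_t:=\{\gamma_x(t)\,|\,x\in K\}$. There are $h_k\in\Gamma$ with $h_ko\to\beta^-$ and $h_k\xi\to\beta^+$. By (G3), we must have $h_k^{-1}o\to\xi$ and $h_k\eta\to\beta^-$. By Lemma~\ref{l:single}(ii) and upper semicontinuity, the sets $K(h_k\eta,h_k\xi)$ converge to a point. Their preimages under $h_k$ are the sets $K_{t_k}$ with $t_k=-b_\xi(h_k^{-1}o)$. These are at bounded distance from $h_k^{-1}o$, and so $t_k\to+\infty$. The same argument applies at $\eta$, since $b_\eta+b_\xi$ is constant on the strip. Hence
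\begin{equation}\label{e:pinch}
\liminf_{t\to+\infty}\operatorname{diam}K_t=\liminf_{t\to-\infty}\operatorname{diam}K_t=0.
\end{equation}

Let $U$ be an open neighborhood of $K$ and $\alpha_k\to(\eta,\xi)$. We fix $\lambda$ small enough for Lemma~\ref{l:window}, and such that $4\lambda$ is smaller than $\inj(M,g)$ and than the distance from $K$ to $X\setminus U$. By \eqref{e:pinch}, there are $s<0<t$ such that $K_s$ and $K_t$ have diameter less than $\lambda/3$. We pick $x_0\in K$, and set $z:=\gamma_{x_0}(s)$ and $y:=\gamma_{x_0}(t)$. By \eqref{e:limit} and the convergence $\alpha_kz\to\xi$, we have
\[
t-s+d(y,\alpha_kz)-\tau(\alpha_k)\longrightarrow t-s+b_\xi(y)-b_\xi(z)+\psi(z)=0.
\]
For $x\in K$, let $j(x)\in P_{\alpha_k}$ be the path whose period is the concatenation of the following four geodesics: the short one from $z$ to $\gamma_x(s)$, the segment $\gamma_x|_{[s,t]}$, the short one from $\gamma_x(t)$ to $y$, and a fixed minimal one from $y$ to $\alpha_kz$. For large $k$, this defines a continuous map $j:K\to P_{\alpha_k}(\lambda)$ such that $j(x)$ passes through $x$. The composition $w\circ j$ is $4\lambda$-close to the inclusion $K\hookrightarrow U$, and hence homotopic to it within $U$. The Hilbert manifold $P_{\alpha_k}(\lambda)$ has the rational cohomology of a point, by Proposition~\ref{p:acyclic}. So the restriction $H^q(U)\to H^q(K)$ vanishes for all $q>0$. As $H^q(K)$ is the direct limit of the groups $H^q(U)$, and $K$ is connected, $K$ is acyclic.
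\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Enclosed points}
In this subsection $M$ is a closed 3-manifold that admits a metric of curvature $-1$, and $g$ is a metric on $M$ satisfying $(\mathrm I_\epsilon)$. Thus $X\cong\R^3$, $\partial X\cong S^2$, and the results of Section~\ref{s:strips} apply.

The lines of $g$ are uniform quasi-geodesics for the metric of curvature $-1$. So there is $D$ such that each strip $A(\eta,\xi)$ is contained in $T(\eta,\xi)$, the closed $D$-neighborhood of the geodesic from $\eta$ to $\xi$, both taken for the metric of curvature $-1$. The complement of $T(\eta,\xi)$ is connected. We denote by $O(\eta,\xi)$ the component of $X\setminus A(\eta,\xi)$ that contains it. We say that the strip $A(\eta,\xi)$ \emph{encloses} the points of the other components. By Alexander duality,
\begin{equation}\label{e:Alexander}
A(\eta,\xi)\text{ encloses some point}\iff H^2_c(A(\eta,\xi))\cong H^1(K(\eta,\xi))\neq0.
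\end{equation}
Moreover $H^q(K(\eta,\xi))\cong H^{q+1}_c(A(\eta,\xi))=0$ for $q\geq2$. By Lemma~\ref{l:connected}, it follows that $K(\eta,\xi)$ is acyclic if and only if the strip encloses no point.

\begin{lemma}\label{l:injective}
Let $A_1$ and $A_2$ be two strips with exactly one endpoint in common. Then $A_1$ encloses no point of $A_2$, and no point is enclosed by both strips.
\end{lemma}

\begin{proof}
Let $T_i$ and $O_i$ be the sets associated with $A_i$. The two strips are disjoint, since distinct lines with a common endpoint are. The strip $A_2$ is connected and is not contained in $T_1$, so $A_2\subset O_1$. This is the first assertion, and in the same way $A_1\subset O_2$. Let $Y\neq O_1$ be a component of $X\setminus A_1$. The set $Y\cup A_1$ is connected, is disjoint from $A_2$, and meets $O_2$. Hence $Y\subset O_2$.
\end{proof}

We denote by $X_\xi\subset X$ the union of all the lines with endpoint $\xi$. By compactness, the set of pairs $(x,\xi)$ with $x\in X_\xi$ is closed in $X\times\partial X$.

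\begin{lemma}\label{l:hole}
If $X_\xi\neq X$, then some strip $A(\eta,\xi)$ encloses a point.
\end{lemma}

\begin{proof}
Set $Y:=X_\xi\cap b_\xi^{-1}(0)$, so that $X_\xi\cong Y\times\R$. Sending a point of $Y$ to the other endpoint of the line through it defines a proper continuous surjection $Y\to\partial X\setminus\{\xi\}\cong\R^2$, whose fibers are the sets $K(\eta,\xi)$. If no strip $A(\eta,\xi)$ encloses a point, all the fibers are acyclic. The Vietoris-Begle theorem then gives $H^3_c(X_\xi)\cong H^2_c(\R^2)\neq0$, and therefore $X_\xi=X$.
\end{proof}

\subsection{Proofs of Theorems~\ref{mt:B} and~\ref{mt:A}}

\begin{proof}[Proof of Theorem~\ref{mt:B}]
Assume that only finitely many geometrically distinct closed geodesics have conjugate points. By Lemma~\ref{l:finite}, we are in the setting of the previous subsection. We claim that
\begin{equation}\label{e:full}
X_\xi=X,\qquad\forall\xi\in\partial X.
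\end{equation}

For $x\in X$, we consider the open set $V_x:=\{\xi\in\partial X\,|\,x\notin X_\xi\}$, and the set
\[
R_x:=\big\{(\eta,\xi)\in\partial^2X\ \big|\ x\notin O(\eta,\xi)\big\}.
\]
If $x\in O(\eta,\xi)$, some compact path joins $x$ to $X\setminus T(\eta,\xi)$ and misses $A(\eta,\xi)$, and the same path works for all nearby pairs. So $R_x$ is closed. It is compact, since $x\in T(\eta,\xi)$ for all $(\eta,\xi)\in R_x$. Let $S_x\subset\partial X$ be its projection to the second factor. Note that, for $\xi\in V_x$, we have $(\eta,\xi)\in R_x$ if and only if $A(\eta,\xi)$ encloses $x$.

Assume that \eqref{e:full} fails, so that the open set $V_0:=\{\xi\,|\,X_\xi\neq X\}$ is non-empty. Fix a countable dense set $Q\subset X$. If $\xi\in V_0$, Lemma~\ref{l:hole} provides a strip $A(\eta,\xi)$ that encloses a non-empty open set, and hence a point $x\in Q$. By the first assertion of Lemma~\ref{l:injective}, we have $x\notin X_\xi$. Therefore
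\[
V_0=\bigcup_{x\in Q}V_x\cap S_x.
\]
Each set $V_x\cap S_x$ is closed in the open set $V_x$. By Baire's theorem, one of them contains a non-empty open set $V\subset\partial X$.

By Lemma~\ref{l:injective}, for each $\xi\in V$ there is exactly one point $f(\xi)\in\partial X$ such that $A(f(\xi),\xi)$ encloses this $x$. The map $f:V\to\partial X$ has a closed graph, since $R_x$ is compact, and so it is continuous. By Lemma~\ref{l:injective} again, $f$ is injective. Invariance of domain implies that $f$ is a homeomorphism onto an open subset of $\partial X\cong S^2$. If $G$ is the set given by Proposition~\ref{p:generic}, then $G\cap V$ and $f^{-1}(G)$ are both residual in $V$. So there is $\xi\in G\cap V$ with $f(\xi)\in G$. The set $K(f(\xi),\xi)$ is then acyclic, while the strip $A(f(\xi),\xi)$ encloses $x$. This contradicts \eqref{e:Alexander}, and proves \eqref{e:full}.

Finally, fix $x\in X$. By \eqref{e:full}, for each $\xi\in\partial X$ there is a unique line through $x$ directed towards $\xi$. Its velocity at $x$ defines a continuous injective map $\partial X\to S_xX$ between 2-spheres, which must be onto. So every geodesic of $X$ is a line, and $(M,g)$ has no conjugate points.
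\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:A}]
By Theorem~\ref{t:AM}, $M$ is aspherical and $\pi_1(M)$ contains no copy of $\Z^2$. By the geometrization theorem \cite{MT14}, $M$ or its orientation double cover admits a metric of curvature $-1$. We lift $g$ to this manifold. All its closed geodesics are hyperbolic and have index zero, and hence none of them has conjugate points. We conclude by Theorem~\ref{mt:B}.
\end{proof}

\subsection{Proofs of Theorem~\ref{mt:C} and Corollary~\ref{mt:D}}
We prove a more precise statement, which is the counterpart of Theorem~\ref{mt:B} in arbitrary dimension.

\begin{theorem}\label{t:uniform}
Let $(M,g)$ be a closed aspherical Riemannian manifold of dimension $n\geq2$ with Gromov hyperbolic fundamental group. Assume that the orbits of all minimizing closed geodesics lie in a compact hyperbolic set $\Lambda\subset SM$. Then either $\Lambda=SM$, so that the geodesic flow is Anosov, or infinitely many geometrically distinct closed geodesics have conjugate points.
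\end{theorem}

\begin{proof}
Assume that the second alternative fails. By Lemma~\ref{l:finite} and Remark~\ref{r:axes}, conditions $(\mathrm I_\epsilon)$ and (U) hold. Let $\mathcal L\subset SX$ be the closed set of the initial velocities of lines. By Lemma~\ref{l:single}(i), every pair in $\partial^2X$ is joined by a unique line, and this line is tangent to $\Lambda$. Therefore
\[
\mathcal L\longrightarrow\partial^2X\times\R,\qquad \dot\gamma(0)\longmapsto\big(\gamma(-\infty),\gamma(+\infty),b_{\gamma(+\infty)}(\gamma(0))\big)
\]
is a continuous bijection. It is proper by (G1), and hence a homeomorphism. By \eqref{e:BM}, we have $H_c^{2n-1}(\mathcal L)\neq0$. Since $SX$ is a connected manifold of dimension $2n-1$, we conclude that $\mathcal L=SX$, and thus $\Lambda=SM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:C}]
If the flow is Anosov, then $\Lambda_g$ is hyperbolic, and the indices are even by \cite[Prop.~4.1]{AM26}. Conversely, assume these two properties. By Theorem~\ref{t:AM}, $M$ is aspherical and no closed geodesic has conjugate points. If $n=3$, the group $\pi_1(M)$ is Gromov hyperbolic by geometrization, as in the proof of Theorem~\ref{mt:A}. Theorem~\ref{t:uniform} then gives $\Lambda_g=SM$, and the flow is Anosov.
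\end{proof}

\begin{proof}[Proof of Corollary~\ref{mt:D}]
By continuity, the curvature bound holds for all planes containing a vector of $\Lambda_g$. The usual invariant cones for the Jacobi equation \cite{KH95} show that $\Lambda_g$ is a hyperbolic set, and the second variation formula shows that all closed geodesics have index zero. As in the previous proof, $\Lambda_g=SM$. So the bound holds for all planes.
\end{proof}

\end{document}
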